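\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\QL}{\textsl{OWL\,2\,QL}}
\newcommand{\q}{\boldsymbol q}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\ind}{\mathsf{ind}}
\newcommand{\Span}{\textsc{Span}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\pe}{\mathsf{pe}}
\newcommand{\ndl}{\mathsf{ndl}}
\newcommand{\fo}{\mathsf{fo}}

\begin{document}

\title{Tight Exponential Bounds for Query Rewriting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the worst-case size of positive existential and nonrecursive Datalog rewritings, for conjunctive queries and \QL{} ontologies of size $n$, is $2^{\Theta(n)}$. The lower bound rests on a new result in circuit complexity: an explicit $n$-ary monotone function that needs monotone circuits of size $2^{\Omega(n)}$. We also prove that, for every query and ontology, the size of the shortest rewritings is determined by the circuit complexity of one Boolean function, which describes the answers over data with a single individual. It follows that over a fixed ontology all queries have polynomial-size nonrecursive Datalog rewritings, and polynomial-size positive existential rewritings with equality. Without equality, the latter can be exponential.
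\end{abstract}

\section{Introduction}

In ontology-based data access (OBDA), a conjunctive query (CQ) $\q$ and an ontology $\T$ are compiled into a \emph{rewriting}, a query that returns the certain answers when evaluated on the data alone. For \QL{} ontologies, first-order (FO), positive existential (PE) and nonrecursive Datalog (NDL) rewritings always exist~\cite{CDLLR07,ACKZ09}. The question is how large they have to be.

Gottlob and Schwentick~\cite{GS12} obtained polynomial rewritings with the help of two extra constants. Kikot, Kontchakov, Podolskii and Zakharyaschev~\cite{KKPZ12} showed that \emph{pure} rewritings, which have no such constants, can be exponential. Their main theorem encodes a monotone function in NP by a CQ and an ontology whose rewritings behave like circuits for that function. Its upper bounds concern signatures with one constant. Its lower bounds, for queries and ontologies of size $O(n)$, give $2^{\Omega(n^{1/4})}$ for PE-rewritings and $2^{\Omega((n/\log n)^{1/12})}$ for NDL-rewritings. Later work~\cite{GKKPSZ14,KKPZ14,BKKPZ18} classified the blow-up by the shape of queries and the depth of ontologies, again by importing known circuit bounds.

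This method cannot give a better exponent than circuit complexity supplies. Pitassi and Robere~\cite{PR17} proved a $2^{\Omega(n)}$ bound for monotone formulas. For monotone circuits, which correspond to NDL-rewritings, the best bound for an explicit $n$-ary function has been $2^{n^{1/2-o(1)}}$~\cite{CKR22}, and reaching $2^{\Omega(n)}$ is a long-standing problem~\cite{CKR22,CFMSY26}. Two more questions were posed in~\cite{KKPZ12}. Can one fixed ontology force exponential PE- or NDL-rewritings? How do the sizes of FO- and NDL-rewritings compare?

Our results are the following.
\begin{itemize}\itemsep=0pt
\item[--] An explicit $n$-ary monotone function, computable in polynomial time, needs monotone circuits of size $2^{\Omega(n)}$ (Theorem~\ref{t:circuit}).
\item[--] For \emph{every} CQ and ontology, the shortest PE-, NDL- and FO-rewritings over arbitrary data have essentially the size of the smallest monotone formula, monotone circuit and formula for one associated Boolean function (Theorem~\ref{t:main}).
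\item[--] The worst-case size of PE- and NDL-rewritings is $2^{\Theta(n)}$. The hard instances have FO-rewritings of size $n^{O(\log n)}$ (Theorems~\ref{t:upper} and~\ref{t:lower}).
\item[--] Over any fixed ontology, all CQs have polynomial NDL-rewritings and polynomial PE-rewritings with equality (Corollary~\ref{c:fixed}). Equality-free PE-rewritings can need size $2^{\Omega(n)}$ over a fixed ontology (Theorem~\ref{t:noeq}).
\end{itemize}
The circuit bound is proved by a top-down argument that combines shattering with a one-way communication bound. The characterisation of rewritings comes from running the construction of~\cite{GS12} on pairs of individuals in place of the two constants, without testing that they are distinct.

\section{\QL{} and Certain Answers}

We use the ontology language of~\cite{KKPZ12}. A \emph{role} $R$ is a role name $P$ or its inverse $P^-$. A \emph{basic concept} $B$ is $\bot$, a concept name or $\exists R$. A \emph{TBox} $\T$ is a finite set of inclusions of the forms
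\[
B\sqsubseteq B',\quad B\sqsubseteq\exists R.B',\quad R\sqsubseteq R',\quad B\sqcap B'\sqsubseteq\bot,\quad R\sqcap R'\sqsubseteq\bot,
\]
with their usual first-order reading. An \emph{ABox} $\A$ is a finite nonempty set of ground atoms, and $\ind(\A)$ is its set of individuals. A \emph{CQ} $\q(\vec x)$ is a nonempty conjunction of atoms in which the variables other than the \emph{answer variables} $\vec x$ are existentially quantified. It is \emph{Boolean} if $\vec x$ is empty. As in~\cite{BKKPZ18}, CQs have no constants, since these can be treated as answer variables. A tuple $\vec a$ is a \emph{certain answer} if $\T,\A\models\q(\vec a)$.

We need three standard facts~\cite{CDLLR07,ACKZ09}.
\begin{description}\itemsep=0pt
\item[\normalfont(Q1)] Certain answers are preserved under homomorphisms of ABoxes.
\item[\normalfont(Q2)] If $\A$ is inconsistent with $\T$, then so is a subset with at most two atoms. Otherwise, the certain answers are the answers in the \emph{chase} of $\A$. This is the union of the chases of the single atoms of $\A$, which share no anonymous elements. In both cases, a certain answer follows from at most $|\q|+2$ atoms of $\A$.
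\item[\normalfont(Q3)] Deciding $\T,\A\models\q(\vec a)$, with all of these as input, is in NP.
\end{description}

\section{Rewritings}

Given $\q$ and $\T$, let $\Sigma$ be the set of predicates occurring in them. ABoxes are over $\Sigma$, and $\I_\A$ is $\A$ viewed as a structure with domain $\ind(\A)$.

An \emph{FO-rewriting} is a constant-free formula $\q'(\vec x)$, possibly with equality, such that $\T,\A\models\q(\vec a)$ iff $\I_\A\models\q'(\vec a)$ for all $\A$ and all $\vec a\subseteq\ind(\A)$. It is a \emph{PE-rewriting} if it uses only $\exists$, $\land$ and $\lor$. An \emph{NDL-rewriting} is a nonrecursive Datalog program, without constants or built-in predicates, whose goal predicate holds of exactly the certain answers. Allowing equality in formulas follows~\cite{BKKPZ18}. We return to this point in Section~\ref{s:noeq}.

Size is the number of symbols, each name counting as one. We write $\pe(\q,\T)$, $\ndl(\q,\T)$ and $\fo(\q,\T)$ for the minimal sizes of the three kinds of rewritings.

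Take a Boolean variable $p_S$ for each $S\in\Sigma$. For an assignment $\alpha$, let $\A_\alpha$ consist of the atoms $S(a)$ or $S(a,a)$ with $\alpha(p_S)=1$, where $a$ is a fixed individual. Define
\[
f_{\q,\T}(\alpha)=1\qquad\text{iff}\qquad\T,\A_\alpha\models\q(a,\dots,a).
\]
This function is monotone, with value $0$ on the all-zero input and $1$ on the all-one input. It serves as a source of lower bounds in~\cite{KKPZ12,BKKPZ18}.

\section{Boolean Functions and Monotone Circuits}

Circuits have $\land$-, $\lor$- and $\neg$-gates of fan-in at most two, and their size is the number of nodes, inputs included. We write $C^+(f)$, $L^+(f)$ and $L(f)$ for the minimal size of a monotone circuit, a monotone formula and a formula computing $f$. A \emph{nondeterministic} circuit computes $f$ if $f(\alpha)=1$ holds exactly when the circuit accepts $(\alpha,\beta)$ for some $\beta$. Logarithms are binary. The \emph{density} of a set is its probability under the uniform distribution.

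The proof in this section uses the rectangles of Karchmer and Wigderson~\cite{KW90}. Composing with an index gadget and discarding exceptional rows and columns follow Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS20}, whose gadget has polynomial size. Ours has constant size. The function is a span program for lifted parity constraints, as in~\cite{GKRS19}, and critical assignments are used as in~\cite{GP18}. Shattering appears in the top-down arguments of~\cite{GRSS23}, and the counting in Lemma~\ref{l:clean}\,(i) is related to the encoding argument of~\cite{ALWZ21}.

\subsection*{The function}

There is a constant $h\in(0,1]$ such that, for every large even $N$, one can construct in polynomial time a cubic graph $G=(V,E)$ on $N$ vertices in which at least $h|S|$ edges leave each $S\subseteq V$ with $|S|\le N/2$~\cite{Alon21}. Let $k=|E|=3N/2$. We choose the following constants in order; none depends on $N$:
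\begin{itemize}\itemsep=0pt
\item[--] $\eps=h/300$;
\item[--] an integer $B$ with $\eps B/2>3+\log(B+1)$, and $\ell=2^B$;
\item[--] $\gamma>0$ so small that a set of size $\ell k$ has at most $2^{\eps^2k/3}$ subsets of size at most $\gamma k$;
\item[--] an integer $m$ with $\ell\bigl(\exp(-m/8)+4\sqrt{(\log m+4)/m}\,\bigr)\le\gamma/100$.
\end{itemize}

A \emph{cell} is a pair $(e,i)\in E\times\zo^B$. It contains $m$ \emph{positions} $(e,i,s)$, $1\le s\le m$, which we call positions of the edge $e$. Fix a vertex $v_0$.

The function $\Span_n$ has a variable $p_{v,\xi}$ for each vertex $v$ and each choice $\xi$ of one position for each of the three edges at $v$. Thus $n=N(\ell m)^3=\Theta(k)$. Consider vectors over $\mathbb F_2$ whose coordinates are the vertices and the positions. The vector of $p_{v,\xi}$ has ones exactly at $v$ and at the three positions in $\xi$. The \emph{target} has ones exactly at the vertices. We let $\Span_n(\alpha)=1$ iff the target lies in the span of the vectors of the variables that are true under $\alpha$.

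This function is monotone. It has nondeterministic circuits of size $O(n)$, which guess a set of true variables and add up their vectors. It asks whether a linear system is solvable, so it is computable in polynomial time and has formulas of size $n^{O(\log n)}$~\cite{Mul87}.

\begin{theorem}\label{t:circuit}
For all sufficiently large even $N$, we have $C^+(\Span_n)>2^k$. Hence $C^+(\Span_n)=2^{\Omega(n)}$.
\end{theorem}

For the rest of this section, suppose that $N$ is large and that a monotone circuit with at most $2^k$ nodes computes $\Span_n$.

\subsection*{Rectangles}

An assignment $z\in\zo^E$ \emph{violates} $v$ if $\bigoplus_{e\ni v}z_e\ne[v=v_0]$, where $[v=v_0]$ is $1$ for $v=v_0$ and $0$ otherwise. It is \emph{critical at $v$} if it violates $v$ and no other vertex. Flipping the bit of an edge $vv'$ turns an assignment critical at $v$ into one critical at $v'$. The all-zero assignment is critical at $v_0$.

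Call $J\subseteq E$ \emph{small} if $|J|\le\eps k$. After a small $J$ is deleted, some component $V_J$ has more than $N/2$ vertices, since otherwise expansion gives $2|J|\ge hN$. All edges leaving $V_J$ are in $J$, so
\begin{equation}\label{e:giant}
|V\setminus V_J|\le|J|/h\le N/200.
\end{equation}

A \emph{pointer} $x$ chooses one position for each edge. A \emph{table} $y$ assigns a bit to every position. Reading $y$ at the positions of $x$ gives an assignment $y(x)\in\zo^E$.

Let $\alpha_x$ make $p_{v,\xi}$ true iff $\xi\subseteq x$. The vectors of these variables add up to the target, so $\Span_n(\alpha_x)=1$. Let $\beta_y$ make $p_{v,\xi}$ true iff the bits of $y$ on $\xi$ have parity $[v=v_0]$. The linear form with coefficients $y$ on positions and $[v=v_0]$ on vertices vanishes on the vectors of these variables, but not on the target. So $\Span_n(\beta_y)=0$.

For a node $u$ of the circuit, put
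\[
X_u=\{x\mid u(\alpha_x)=1\},\qquad Y_u=\{y\mid u(\beta_y)=0\}.
\]
The rectangle $X_u\times Y_u$ of the output contains all pairs. The rectangle of a gate is covered by those of its two children. For every pair $(x,y)$ in the rectangle of an input $p_{v,\xi}$, the assignment $y(x)$ violates $v$.

We shall walk from the output to an input, keeping inside the current rectangle a complete copy of a simpler instance on all but $\eps k$ edges. Moving to a child destroys the copy, and we rebuild it from a single pair $(x,y)$. Lemmas~\ref{l:alice}--\ref{l:clean} provide the means to do so. Lemma~\ref{l:hide} ensures that the edges lost in rebuilding do not cut off the violated vertex.

\subsection*{Shattering and cleaning}

A set $\mathcal F\subseteq\zo^t$ \emph{shatters} a set of coordinates if its members realise all patterns on these coordinates. By Pajor's lemma~\cite{Pajor85}, $\mathcal F$ shatters at least $|\mathcal F|$ sets.

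An \emph{index vector} $I=(i_e)_{e\in E}\in\zo^{Bk}$ chooses a cell $(e,i_e)$ for each edge. The cells of a pointer $x$ form its index vector $I(x)$. A \emph{list} $\sigma$ chooses one position in every cell. We write $\sigma(I)$ for the pointer with index vector $I$ that lies on $\sigma$. We write $\sigma[x]$ for the list that agrees with $x$ in the cells of $x$ and with $\sigma$ elsewhere. A set of cells is \emph{light} if it has at most $\gamma k$ elements. Put
\[
\Lambda=2^{(1-\eps/2)Bk},\qquad D=\ell k(\log m+4).
\]

\begin{lemma}\label{l:alice}
Any set of at least $2^{-k}\Lambda$ index vectors shatters a set of coordinates that contains two bits of $i_e$ for each edge $e$ outside some small set.
\end{lemma}
\begin{proof}
Consider the sets of coordinates that contain at most one bit of $i_e$ for more than $\eps k$ edges. There are at most $2^k\cdot2^{Bk}\bigl((B+1)2^{-B}\bigr)^{\eps k}$ of them. By the choice of $B$ this is less than $2^{-k}\Lambda$, so Pajor's lemma gives a shattered set that is not among them.
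\end{proof}

\begin{lemma}\label{l:bob}
Let $Y$ be a set of tables of density at least $2^{-D}$. For at least $99\%$ of the lists $\tau$, there is a light set $C$ such that $Y$ shatters the positions of $\tau$ in the cells outside $C$.
\end{lemma}
\begin{proof}
There are $t=\ell km$ positions. By Pajor's lemma, the shattered sets have density at least $2^{-D}$ among all sets of positions. Let $W$ be a uniformly random set of positions, $W^*$ a nearest shattered set in Hamming distance, and $d$ their distance. The function $d$ is $1$-Lipschitz, so McDiarmid's inequality~\cite{McD89} gives
\[
2^{-D}\le\Pr[d=0]\le\exp\bigl(-2(\mathbb Ed)^2/t\bigr).
\]
Hence $\mathbb Ed\le\sqrt{tD}$.

In each cell, let $\tau$ choose a uniformly random position from $W$, or from the whole cell if $W$ misses it. By symmetry and the independence of cells, $\tau$ is a uniformly random list. Let $C$ be the set of cells where the chosen position is not in $W^*$. The other positions of $\tau$ form a subset of $W^*$ and so are shattered.

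By Hoeffding's inequality, a cell has fewer than $m/4$ positions in $W$ with probability at most $\exp(-m/8)$. In any other cell, each position of $W\setminus W^*$ is chosen with probability at most $4/m$. Therefore
\[
\mathbb E|C|\le\ell k\exp(-m/8)+\tfrac4m\sqrt{tD}\le\gamma k/100,
\]
and Markov's inequality completes the proof.
\end{proof}

Call a list $\tau$ \emph{good for $x$ in $X$} if, for every light set $C$ containing no cell of $x$, at least $\Lambda$ index vectors $I$ have no cell in $C$ and satisfy $\tau[x](I)\in X$.

\begin{lemma}\label{l:clean}
There are a set $X^*$ of pointers and a set $Y^*$ of tables with the following properties, where $X^*_u=X_u\cap X^*$ and $Y^*_u=Y_u\cap Y^*$.

{\rm(i)} $X^*$ has density at least $1/2$. For every node $u$ and every $x\in X^*_u$, at least $99\%$ of the lists are good for $x$ in $X^*_u$.

{\rm(ii)} Every assignment of bits to the positions of a list extends to a table in $Y^*$. For every node $u$, the set of its extensions in $Y^*_u$ is empty or has density at least $2^{-D}$.
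\end{lemma}
\begin{proof}
(i) Start with all pointers in $X^*$. As long as some $u$ and $x\in X^*_u$ violate the condition on lists, remove $x$ from $X^*$ and charge it to $u$. Let $R_u$ be the set of pointers charged to $u$, in order of removal.

When $x\in R_u$ was removed, all later members of $R_u$ were still in $X^*_u$. So, for more than $1\%$ of the lists $\tau$, the following event holds: for some light $C$, the pointer $x$ is among the last $\Lambda$ members of
\[
R_u\cap\{\tau[x](I)\mid I\text{ has no cell in }C\}.
\]
Now choose $x$ and $\tau$ uniformly and independently. Then $\sigma=\tau[x]$ and $I(x)$ are uniform and independent, and $x=\sigma(I(x))$. For fixed $\sigma$ and $C$, at most $\Lambda$ values of $I(x)$ produce the event. Summing over the light sets, we bound the density of $R_u$ by
\[
100\cdot2^{\eps^2k/3}\cdot\Lambda\,2^{-Bk}\le100\cdot2^{-2k}.
\]
There are at most $2^k$ nodes, so fewer than half of the pointers are removed.

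(ii) Start with all tables in $Y^*$. As long as some set of extensions in some $Y^*_u$ is nonempty and has density below $2^{-D}$, remove it from $Y^*$. Each combination of a node, a list and an assignment is used at most once. The removed tables thus have density at most $2^k(2m)^{\ell k}2^{-D}<2^{-\ell k}$. The extensions of a given assignment have density $2^{-\ell k}$, so one of them remains.
\end{proof}

\subsection*{Hiding the violated vertex}

\begin{lemma}\label{l:hide}
Let $J$ be small, let $F=E\setminus J$, and let $z^\circ$ be critical at a vertex of $V_J$. Choose $v\in V_J$ uniformly, and then $z$ uniformly among the assignments that are critical at $v$ and agree with $z^\circ$ on $J$. Independently, choose uniform $a\in\zo^F$ and $b\in\zo^{F\times\zo}$, and put $c_e=z_e\oplus b_{e,a_e}$ for $e\in F$.

Suppose that $M$ is a function of $b$ with at most $2^{\eps^2k}$ values, and that $J'$ is a function of $(a,c,M)$ whose values are small sets. Then $\Pr[v\notin V_{J'}]\le0.07$.
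\end{lemma}
\begin{proof}
Put $\lambda_e=b_{e,a_e}$ and $\bar\lambda_e=b_{e,1-a_e}$. All these bits and $a$ are independent and uniform. Consider the mutual information $\delta_e=\mathrm I(M;\lambda_e\mid a,\lambda_{-e})$, where $\lambda_{-e}$ is $\lambda$ without its entry at $e$. Flipping $a_e$ preserves the distribution of $(a,b)$ and exchanges $\lambda_e$ with $\bar\lambda_e$. So, for any fixed order of $F$,
\[
\delta_e=\mathrm I(M;\bar\lambda_e\mid a,\lambda_{-e})\le\mathrm I(M;\bar\lambda_e\mid a,\lambda,\bar\lambda_{<e}).
\]
The inequality holds because $\bar\lambda_e$ is independent of all the conditioning variables. The chain rule now gives $\sum_e\delta_e\le\mathrm H(M)\le\eps^2k$, and hence $\sum_e\sqrt{\delta_e}\le\eps k$.

Let $\Delta$ denote total variation distance. By Pinsker's inequality, the law of $(a,\lambda,M)$ is within $\sqrt{\delta_e}$ of the law obtained by replacing $\lambda_e$ with a fresh random bit. Flipping $\lambda_e$ therefore changes it by at most $2\sqrt{\delta_e}$.

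For $v\in V_J$, let $P_v$ be the law of $(a,c,M)$ given $v$. If $e=vv'\in F$ lies in $V_J$, flipping $z_e$ is a bijection between the choices of $z$ for $v$ and those for $v'$. Since $c=\lambda\oplus z|_F$ and $z$ is independent of $(a,\lambda,M)$, we get $\Delta(P_v,P_{v'})\le2\sqrt{\delta_e}$. For all $v\notin V_J$, let $P_v$ be one arbitrary fixed law. Then
\[
\sum_{vv'\in E}\Delta(P_v,P_{v'})\le|J|+2\sum_{e\in F}\sqrt{\delta_e}\le3\eps k.
\]

Every $\varphi\colon V\to\mathbb R$ satisfies
\[
\frac1{N^2}\sum_{v,v'\in V}|\varphi(v)-\varphi(v')|\le\frac2{hN}\sum_{vv'\in E}|\varphi(v)-\varphi(v')|.
\]
For indicator functions this is expansion, and the general case follows by integrating over level sets. Apply it to $\varphi(v)=P_v(\omega)$ and sum over the outcomes $\omega$. The average of $\Delta(P_v,P_{v'})$ over all pairs $v,v'\in V$ is then at most $9\eps/h=0.03$.

By~\eqref{e:giant}, the average of $P_{v'}[v\notin V_{J'}]$ over all pairs is at most $0.005$. So the average of $P_v[v\notin V_{J'}]$ over $V$ is at most $0.035$. Its average over $V_J$ is at most twice that.
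\end{proof}

\subsection*{From the output to an input}

Call a node $u$ \emph{hard} if there are a list $\sigma$, a small set $J$ with complement $F$, an assignment $z^\circ$ critical at a vertex of $V_J$, and
\begin{itemize}\itemsep=0pt
\item[--] pointers $x^{a,c}\in X^*_u$ lying on $\sigma$, for all $a,c\in\zo^F$,
\item[--] tables $y^b\in Y^*_u$, for all $b\in\zo^{F\times\zo}$,
\end{itemize}
such that, for all $a$, $b$ and $c$,
\begin{equation}\label{e:copy}
y^b(x^{a,c})_e=\begin{cases}b_{e,a_e}\oplus c_e&\text{if }e\in F,\\ z^\circ_e&\text{if }e\in J.\end{cases}
\end{equation}

We construct such families as follows. Suppose that $\sigma(I)\in X^*_u$ for all $I$ in a set $\mathcal F$, and that $\mathcal F$ shatters a set consisting of two distinguished bits of $i_e$ for each $e\notin J$. Let $x^{a,c}=\sigma(I)$, where $I\in\mathcal F$ has distinguished bits $(a_e,c_e)$ at each $e\notin J$. Define the \emph{$b$-label} of a cell $(e,i)$ to be $z^\circ_e$ if $e\in J$. Otherwise it is $b_{e,i'}\oplus i''$, where $i',i''$ are the distinguished bits of $i$. Then~\eqref{e:copy} holds provided that $y^b$ gives every position used by these pointers the $b$-label of its cell.

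\begin{lemma}\label{l:root}
The output node is hard.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:clean}\,(i) and averaging, there is a list $\sigma$ such that $\sigma(I)\in X^*$ for at least half of all $I$. Lemma~\ref{l:alice} provides $J$ and the distinguished bits. Take any $z^\circ$ critical at a vertex of $V_J$. By Lemma~\ref{l:clean}\,(ii), for each $b$ some table in $Y^*$ gives all positions of $\sigma$ the $b$-labels of their cells.
\end{proof}

\begin{lemma}\label{l:step}
Every hard gate has a hard child.
\end{lemma}
\begin{proof}
Let $u$ be hard, with children $u_0$ and $u_1$. Choose $v,z,a,b,c$ as in Lemma~\ref{l:hide} and, independently, a uniformly random list $\tau$. Put $x=x^{a,c}$ and $y=y^b$. By~\eqref{e:copy}, we have $y(x)=z$.

\emph{The message.} If $y\in Y_{u_j}$, let $Y_j$ be the set of tables in $Y^*_{u_j}$ that agree with $y$ on $\sigma$. It contains $y$, so its density is at least $2^{-D}$ by Lemma~\ref{l:clean}\,(ii). Let $M_j$ be the first light set such that $Y_j$ shatters the positions of $\tau$ outside it. If there is no such set, or if $y\notin Y_{u_j}$, let $M_j=\bot$. For fixed $\tau$, the pair $M=(M_0,M_1)$ is a function of $b$. It has at most $(2^{\eps^2k/3}+1)^2\le2^{\eps^2k}$ values.

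\emph{The new small set.} Call $j$ \emph{usable} if $M_j\ne\bot$, $x\in X_{u_j}$, and $\tau$ is good for $x$ in $X^*_{u_j}$. The rectangle of some child contains $(x,y)$, and $\tau$ is independent of $(x,y)$. By Lemmas~\ref{l:bob} and~\ref{l:clean}\,(i), a usable $j$ exists with probability at least $0.98$.

If there is none, put $J'=\emptyset$. Otherwise take the first usable $j$, let $\sigma'=\tau[x]$, and let $C$ be $M_j$ without the cells of $x$. At least $\Lambda$ index vectors $I$ have no cell in $C$ and satisfy $\sigma'(I)\in X^*_{u_j}$. Classify them by the set of edges at which they agree with $I(x)$, and let $\mathcal F$ be a largest class. Then $|\mathcal F|\ge2^{-k}\Lambda$, so Lemma~\ref{l:alice} gives a small set $J'$ and two distinguished bits for each edge outside it.

With ties broken by a fixed rule, $J'$ is a function of $(a,c,M)$ for each fixed $\tau$. By Lemma~\ref{l:hide}, there is an outcome in which some $j$ is usable and $v\in V_{J'}$. Fix such an outcome.

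\emph{The new copy.} We show that $u_j$ is hard, with $\sigma'$, $J'$ and $z$ in the roles of $\sigma$, $J$ and $z^\circ$. The pointers come from $\mathcal F$ as described above. Given $b'$, use shattering to choose a table in $Y_j$ that gives each position of $\tau$ outside $M_j$ the $b'$-label of its cell.

Consider the position of $\sigma'(I)$ at an edge $e$, for $I\in\mathcal F$. If its cell is not a cell of $x$, then it is a position of $\tau$ outside $M_j$ and has the required value. Otherwise it is the position of $x$ at $e$. In this case all members of $\mathcal F$ agree with $I(x)$ at $e$, so no bit of $i_e$ is shattered and $e\in J'$. The position lies on $\sigma$, where the chosen table agrees with $y$. Its value is thus $z_e$, which is again the $b'$-label of its cell.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:circuit}]
By Lemmas~\ref{l:root} and~\ref{l:step}, some input $p_{v,\xi}$ is hard. By~\eqref{e:copy}, every assignment that agrees with $z^\circ$ on $J$ equals $y(x)$ for a pair in its rectangle. One such assignment is critical at a vertex of $V_J$ other than $v$. It does not violate $v$, which is a contradiction.
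\end{proof}

\section{Circuits, Gates and OBDA}\label{s:encode}

The encoding of circuits in~\cite{KKPZ12} is quadratic, and we need a linear one. Like the encoding in~\cite{KKPZ14}, ours uses a chase of depth two.

Let $\rho=(\rho_1,\rho_2,\rho_3)$ range over the four rows of the truth table of \textsc{nand}, so that $\rho_3=\neg(\rho_1\land\rho_2)$. The TBox $\T_0$ consists of
\begin{gather*}
A\sqsubseteq\exists R,\qquad R\sqsubseteq P^-,\qquad\exists R^-\sqsubseteq\exists Z,\qquad Z\sqsubseteq Q,\\
A\sqsubseteq\exists U_\rho,\qquad U_\rho\sqsubseteq Q^-,\qquad\exists U_\rho^-\sqsubseteq\exists U'_\rho,\qquad U'_\rho\sqsubseteq P,\\
U_\rho\sqsubseteq D_i^-\ \text{ if }\rho_i=0,\qquad U'_\rho\sqsubseteq D_i\ \text{ if }\rho_i=1\qquad(i=1,2,3).
\end{gather*}
In the chase of $A(a)$, the individual $a$ has an $R$-successor $d$, which has a $Z$-successor $o$. It also has $U_\rho$-successors $u_\rho$, each with a $U'_\rho$-successor $u'_\rho$. The remaining edges are
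\[
P(d,a),\quad Q(d,o),\quad P(u_\rho,u'_\rho),\quad Q(u_\rho,a),
\]
together with $D_i(u_\rho,a)$ if $\rho_i=0$, and $D_i(u_\rho,u'_\rho)$ if $\rho_i=1$. We use $a$ to represent the value $1$, and $o$ to represent $0$.

Take a circuit of \textsc{nand}-gates, with a query variable for each node and $w_0$ for the output. For a gate with inputs $w'_1,w'_2$ and output $w'_3$, form the conjunction
\[
Q(c,w_0)\land\bigwedge_{i=1}^3\bigl(D_i(c,s_i)\land P(t_i,s_i)\land Q(t_i,w'_i)\bigr)
\]
with fresh variables $c,s_i,t_i$. If $w_0$ is mapped to $a$, then $c$ must be mapped to some $u_\rho$. This determines the rest: $(s_i,t_i,w'_i)$ goes to $(a,d,o)$ if $\rho_i=0$, and to $(u'_\rho,u_\rho,a)$ if $\rho_i=1$.

Let $\Phi$ be the conjunction of these formulas for all gates and of $A(w_0)$. The matches of $\Phi$ in the chase of $A(a)$ correspond to the accepting computations of the circuit.

\begin{lemma}\label{l:encode}
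Let $g$ be a monotone function of $t$ variables with a nondeterministic circuit of size $s$. There are a Boolean CQ $\q_g$ and a TBox $\T_g$, both of size $O(s)$, such that
\[
f_{\q_g,\T_g}=\bigvee_Sp_S\ \lor\ \bigl(p_A\land g(p_{X_1},\dots,p_{X_t})\bigr),
\]
where $S$ ranges over the role names of $\T_0$.
\end{lemma}
\begin{proof}
Convert the circuit to \textsc{nand}-gates, and let $w_1,\dots,w_t$ be its ordinary inputs. Let $\q_g$ be the existential closure of $\Phi\land\bigwedge_jX_j(w_j)$. Let $\T_g$ extend $\T_0$ by $\exists Z^-\sqsubseteq X_j$ for all $j$, and by $S\sqcap S^-\sqsubseteq\bot$ for all role names $S$.

If $\A_\alpha$ contains a role atom, it is inconsistent. Otherwise it is consistent, and $\q_g$ can hold only if $A(a)\in\A_\alpha$. In that case $X_j$ is true at $o$, and it is true at $a$ iff $X_j(a)\in\A_\alpha$. So $\q_g$ holds iff $g$ accepts some input that is at most $(\alpha(p_{X_1}),\dots,\alpha(p_{X_t}))$ in every coordinate. It remains to use the monotonicity of $g$.
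\end{proof}

\section{The Size of Rewritings}

Fix an arbitrary CQ $\q(\vec x)$ with $r$ answer variables and an arbitrary TBox $\T$. Let $n=|\q|+|\T|$ and $f=f_{\q,\T}$. The next lemma is the two-constant technique of~\cite{GS12} (see also~\cite{Avigad03,KKPZ12}), with free variables in place of the constants.

\begin{lemma}\label{l:theta}
There is a positive existential formula $\theta(u,v,\vec x)$ of size $n^{O(1)}$ such that, for all $\A$ and all $b,b',\vec a$ from $\ind(\A)$,
\[
\I_\A\models\theta(b,b',\vec a)\qquad\text{iff}\qquad b=b'\ \text{ or }\ \T,\A\models\q(\vec a).
\]
\end{lemma}
\begin{proof}
Take variables $y_1,\dots,y_t$, where $t=r+2|\q|+4$ and the first $r$ are $\vec x$. Let $\Gamma$ be a set of $\Sigma$-atoms and equalities over them. Identify variables according to the equalities in $\Gamma$ and read the result as an ABox. Put $g(\Gamma)=1$ iff $\vec x$ is a certain answer over this ABox. By (Q1), $g$ is monotone. By (Q1) and (Q2), $\T,\A\models\q(\vec a)$ iff $\vec a$ extends to a $t$-tuple of individuals whose set $\Gamma$ of true atoms and equalities has $g(\Gamma)=1$.

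By (Q3), $g$ has a nondeterministic circuit of size $n^{O(1)}$. Introduce a Boolean variable for each of its nodes, and write clauses saying that the gates are computed correctly and the output is $1$. For each atom or equality $\eta$, with input node $w_\eta$, add the clause $\eta\lor\neg w_\eta$. Call the resulting CNF $\chi$. As $g$ is monotone, $g(\Gamma)=1$ iff $\chi$ is satisfiable when each $\eta$ is given its truth value in $\Gamma$.

Now regard the Boolean variables $\vec w$ as individual variables. Obtain $\chi'$ by replacing each literal $w$ with $w=v$, and each literal $\neg w$ with $w=u$. Put
\[
\theta=(u=v)\lor\exists y_{r+1}\dots\exists y_t\,\exists\vec w\ \chi'.
\]
Let $b\ne b'$. A satisfying assignment for $\chi$ gives one for $\chi'$, with $b$ for false and $b'$ for true. Conversely, given values satisfying $\chi'$, declare $w$ true iff its value is $b'$. Since $b\ne b'$, this satisfies $\chi$.
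\end{proof}

We can now show that $f$ controls the size of all three kinds of rewritings.

\begin{theorem}\label{t:main}
There are a constant $c$ and a polynomial $p$ such that, for all $\q$ and $\T$,
\begin{align*}
L^+(f)&\le c\,(\pe(\q,\T)+n),&\pe(\q,\T)&\le c\,L^+(f)+p(n),\\
C^+(f)&\le c\,(\ndl(\q,\T)+n),&\ndl(\q,\T)&\le c\,(r+1)\,C^+(f)+p(n),\\
L(f)&\le c\,(\fo(\q,\T)+n),&\fo(\q,\T)&\le c\,L(f)+p(n).
\end{align*}
\end{theorem}
\begin{proof}
The inequalities on the left are proved as in~\cite{KKPZ12}. Over $\A_\alpha$ every variable takes the value $a$. So quantifiers can be dropped, equalities are true, and each predicate becomes a Boolean variable. A PE-rewriting turns into a monotone formula and an FO-rewriting into a formula. An NDL-rewriting turns into a monotone circuit, with a conjunction for each clause and a disjunction for each defined predicate. The result computes $f$ on all nonzero inputs, and a conjunction with $\bigvee_{S\in\Sigma}p_S$ corrects the zero input.

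The inequalities on the right use two consequences of (Q1).
\begin{description}\itemsep=0pt
\item[\normalfont(a)] If $\A$ has a certain answer, then $f(\alpha)=1$, where $\alpha$ marks the predicates that are nonempty in $\A$. Indeed, $\A$ maps homomorphically onto $\A_\alpha$.
\item[\normalfont(b)] If $f(\alpha)=1$, where $\alpha$ marks the predicates $S$ with $S(b)$ or $S(b,b)$ in $\A$, then $(b,\dots,b)$ is a certain answer over $\A$.
\end{description}

\emph{PE-rewritings.} Let $\psi$ be a monotone formula for $f$. Obtain $\psi'$ by replacing $p_A$ with $A(z_A)$ for concept names $A$, and $p_P$ with $P(z_P,z'_P)$ for role names $P$. Let $\vec z$ consist of these new variables, and put
\[
\q'(\vec x)=\exists y\,\exists\vec z\ \Bigl(\psi'\land\bigwedge_{w\in\vec x\cup\vec z}\theta(y,w,\vec x)\Bigr).
\]
If $\vec a$ is a certain answer, all the $\theta$-conjuncts hold whatever the values of $y$ and $\vec z$. Choose $\vec z$ to witness the nonempty predicates. Then $\psi'$ holds by~(a).

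Conversely, suppose that $\q'(\vec a)$ holds but $\vec a$ is not a certain answer. The $\theta$-conjuncts then force all of $\vec x$ and $\vec z$ to take the value $b$ of $y$. As $\psi'$ holds, (b) shows that $\vec a=(b,\dots,b)$ is a certain answer, a contradiction.

\emph{NDL-rewritings.} Define a predicate $\mathit{Dom}$ for the individuals of the ABox, and define equality by $\mathit{Eq}(x,x)\leftarrow\mathit{Dom}(x)$. With one predicate for each subformula, we get a program of polynomial size that defines $\theta$. Take a monotone circuit for $f$, and introduce a predicate $G_u(y,\vec x)$ for each node $u$. For the inputs, use
\begin{align*}
G_{p_A}(y,\vec x)&\leftarrow A(z)\land\theta(y,z,\vec x),\\
G_{p_P}(y,\vec x)&\leftarrow P(z,z')\land\theta(y,z,\vec x)\land\theta(y,z',\vec x).
\end{align*}
An $\land$-gate gets one clause and an $\lor$-gate two, all with the arguments $(y,\vec x)$. The goal is defined by
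\[
\mathit{Goal}(\vec x)\leftarrow G_{\mathit{out}}(y,\vec x)\land\bigwedge_{i=1}^r\theta(y,x_i,\vec x).
\]
If $\vec a$ is a certain answer, then $G_{p_S}(b,\vec a)$ holds iff $S$ is nonempty, and the goal holds by~(a). If it is not, then $G_{p_S}(b,\vec a)$ holds iff $S(b)$ or $S(b,b)$ is in $\A$. The goal would then give $\vec a=(b,\dots,b)$ and contradict~(b).

\emph{FO-rewritings.} Here we can test for distinct individuals, as is done for a particular ontology in~\cite{BKKPRZ17}. Take a formula for $f$ and replace each $p_S$ with $S(y)$ or $S(y,y)$, obtaining $\psi''(y)$. Put
\[
\q'(\vec x)=\exists u\,\exists v\,\bigl(u\ne v\land\theta(u,v,\vec x)\bigr)\ \lor\ \exists y\,\Bigl(\psi''(y)\land\bigwedge_{i=1}^rx_i=y\Bigr).
\]
Both disjuncts return only certain answers. The first returns all of them if $\A$ has at least two individuals, and the second does so otherwise.
\end{proof}

\section{Long and Short Rewritings}

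We begin with an upper bound in terms of two parameters.

\begin{theorem}\label{t:upper}
Suppose that $\T$ has $s$ predicates and $\q$ has $v$ quantified variables. Then $\q$ and $\T$ have PE- and NDL-rewritings of size $2^{\min(s,v)}(|\q|+|\T|)^{O(1)}$.
\end{theorem}
\begin{proof}
Let $n=|\q|+|\T|$. By Theorem~\ref{t:main}, it is enough to bound $L^+(f)$. By (Q2), the inconsistency of $\A_\alpha$ is expressed by a monotone DNF $\mathit{Inc}$ of size $O(n^2)$.

A predicate outside $\T$ holds in the chase only where it is asserted. Hence
\[
f=\mathit{Inc}\lor\Bigl(f'\land\bigwedge_{S\text{ not in }\T}p_S\Bigr),
\]
where $f'$ results from $f$ by setting these $p_S$ to $1$. The function $f'$ is monotone and has $s$ variables. Expanding it as $f'|_{p=0}\lor(p\land f'|_{p=1})$, one variable at a time, gives a monotone formula of size $O(2^s)$.

For the bound in $v$, let $U$ be a set of quantified variables, intended to be those mapped to anonymous elements. Partition the atoms of $\q$ into the smallest classes such that atoms sharing a variable from $U$ are in the same class. Say that $S$ \emph{covers} a class if the class maps into the chase of the atom $S(a)$ or $S(a,a)$, with all variables outside $U$ sent to $a$. By (Q2),
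\[
f=\mathit{Inc}\lor\bigvee_U\ \bigwedge_{\text{classes }K}\ \bigvee_{S\text{ covers }K}p_S.
\]
This formula has size $O(2^vn^2)$.
\end{proof}

\begin{corollary}\label{c:fixed}
For every fixed \QL{} TBox, all CQs have PE- and NDL-rewritings of polynomial size.
\end{corollary}

This gives a negative answer to the first question of~\cite{KKPZ12} for NDL-rewritings and for PE-rewritings with equality. For a fixed TBox, the rewritings can be computed in polynomial time with a constant number of calls to an NP oracle, which supply the truth table of $f'$. The oracle cannot be removed in general unless $\mathrm P=\mathrm{NP}$~\cite{BKKPRZ17}.

Next we show that Theorem~\ref{t:upper} is optimal, up to a constant factor in the exponent, in both of its parameters and in the total size.

\begin{theorem}\label{t:lower}
There are Boolean CQs $\q_n$ and \QL{} TBoxes $\T_n$ of size $O(n)$ such that
\begin{itemize}\itemsep=0pt
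\item[--] all their PE-rewritings and NDL-rewritings have size $2^{\Omega(n)}$;
\item[--] they have FO-rewritings of size $n^{O(\log n)}$ over arbitrary ABoxes.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{l:encode} to $\Span_n$, rounding $n$ down to an admissible value. The function $\Span_n$ is a restriction of $f=f_{\q_n,\T_n}$, so $L^+(f)\ge C^+(f)=2^{\Omega(n)}$ by Theorem~\ref{t:circuit}. The form of $f$ also gives $L(f)=n^{O(\log n)}$. Both claims now follow from Theorem~\ref{t:main}.
\end{proof}

The bound for PE-rewritings alone could also be approached through the formula bound of~\cite{PR17}. For NDL-rewritings, Theorem~\ref{t:main} shows that a new circuit bound was unavoidable.

Theorem~\ref{t:lower} settles one direction of the second question of~\cite{KKPZ12}. The other direction is equivalent to an open problem in complexity theory.

\begin{theorem}
The following are equivalent.

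{\rm(i)} Every sequence of CQs and TBoxes with polynomial-size NDL-rewritings has polynomial-size FO-rewritings.

{\rm(ii)} Every family of Boolean functions with polynomial-size circuits has polynomial-size formulas.
\end{theorem}
\begin{proof}
Theorem~\ref{t:main} shows that (ii) implies (i). For the converse, take a polynomial-size circuit, push its negations to the inputs, and treat the negated inputs as new variables. This gives a monotone function $g$ with a polynomial-size monotone circuit. By Lemma~\ref{l:encode} and Theorem~\ref{t:main}, $\q_g$ and $\T_g$ have polynomial-size NDL-rewritings. By (i) and Theorem~\ref{t:main}, $g$ has polynomial-size formulas, and hence so does the original function.
\end{proof}

\section{Rewritings without Equality}\label{s:noeq}

Our NDL-rewritings use no built-in predicates, but our PE-rewritings use equality. Boolean CQs always have equality-free PE-rewritings, so one may ask whether Corollary~\ref{c:fixed} holds for these too. It does not.

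\begin{theorem}\label{t:noeq}
There are a fixed \QL{} TBox $\T_*$ and Boolean CQs $\q^*_n$ of size $O(n)$ such that every equality-free PE-rewriting for $\q^*_n$ and $\T_*$ has size $2^{\Omega(n)}$.
\end{theorem}
\begin{proof}
Let $\T_*=\T_0\cup\{R\sqsubseteq H^-,\ Z\sqsubseteq H^-\}$. The chase of $A(a)$ acquires the edges $H(o,d)$ and $H(d,a)$. Take a nondeterministic \textsc{nand}-circuit of size $O(n)$ for $\Span_n$ that includes a gate $\bar w_j=\neg w_j$ for each ordinary input $w_j$. Let $\Phi$ be its formula from Section~\ref{s:encode}. With fresh role names $N_j$ and fresh variables $s'_j,t'_j$, let $\q^*_n$ be the existential closure of
\[
\Phi\land\bigwedge_{j=1}^n\bigl(H(\bar w_j,s'_j)\land H(s'_j,t'_j)\land N_j(t'_j,w_0)\bigr).
\]

Let $\q'$ be an equality-free PE-rewriting, put into prenex form. Fix a set of at least two individuals that is larger than the number of variables in $\q'$. For $\alpha\in\zo^n$, let $\mathcal B_\alpha$ contain
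\begin{itemize}\itemsep=0pt
\item[--] $A(b)$ and $H(b,b')$ for all individuals $b,b'$;
\item[--] $N_j(b,b')$ for all $j$ and all $b\ne b'$;
\item[--] $N_j(b,b)$ for all $b$, if $\alpha_j=1$.
\end{itemize}

A match of $\Phi$ sends $w_0$ to an individual $a$ and describes an accepting computation in the tree below $a$. If $w_j$ has value $1$, then $\bar w_j$ goes to $o$. This forces $t'_j$ to go to $a$, and so requires $\alpha_j=1$. If $w_j$ has value $0$, then $\bar w_j$ goes to $a$, and $t'_j$ can go to another individual. Hence $\T_*,\mathcal B_\alpha\models\q^*_n$ iff $\Span_n(\alpha)=1$.

An atom of $\q'$ that is true in $\mathcal B_\alpha$ under some assignment is true under every injective assignment. As $\q'$ is positive, we may evaluate it under one fixed injective assignment. Then the atoms $N_j(z,z)$ have value $\alpha_j$, and all other atoms have values that do not depend on $\alpha$. We obtain a monotone formula of size at most $|\q'|$ for $\Span_n$, and Theorem~\ref{t:circuit} applies.
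\end{proof}

By Corollary~\ref{c:fixed}, the same queries have polynomial PE-rewritings once equality is allowed.

\section{Conclusion}

PE- and NDL-rewritings have worst-case size $2^{\Theta(n)}$. When equality is available, all of this cost is already present on data with one individual, and it disappears if the ontology is fixed. We made no attempt to optimise the constant in the exponent, which is very small. We prove no unconditional superpolynomial bound for FO-rewritings; such a bound is equivalent to $\mathrm{NP}/\mathrm{poly}\not\subseteq\mathrm{NC}^1$~\cite{BKKPZ18}.

Two questions remain. The FO-rewritings in Theorem~\ref{t:lower} are quasipolynomial.

\begin{question}
Can FO-rewritings be polynomial while all NDL-rewritings have size $2^{\Omega(n)}$?
\end{question}

The queries in Theorem~\ref{t:noeq} use role names that do not occur in the TBox.

\begin{question}
Do Boolean CQs over the signature of a fixed TBox always have equality-free PE-rewritings of polynomial size?
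\end{question}

\end{document}
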